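\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Bounded harmonic functions on arbitrary open sets]
{Carleson measure estimates and $\boldsymbol\ve$-approximation for bounded
harmonic functions on arbitrary open sets}
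\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\R^{d+1}$, $d\ge1$, be open. We study two properties of the
bounded harmonic functions on $\Omega$:

\smallskip
(a) a square function Carleson measure estimate;

\smallskip
(b) $\ve$-approximability for every $0<\ve<1$.

\smallskip\noindent
Garnett proved that (a) and (b) are equivalent, and characterized them
geometrically, for domains satisfying both a corkscrew condition and a capacity
density condition. We characterize (b) with no hypothesis on $\Omega$, in terms
of flatness and capacity, and also in terms of coverings by chord-arc domains.
It follows that (b) always implies (a), and that either one of Garnett's two
hypotheses suffices for the converse. Without both of them the converse is
false, but it becomes true when (a) is formulated with Whitney cubes defined by
capacity. Under the capacity density condition alone, (a) and (b) hold exactly
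when the part of $\Omega$ in each ball of radius $r$ can be covered by chord-arc
subdomains of total boundary area $O(r^d)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n=d+1\ge2$ and let $\Omega\ne\R^n$ be a nonempty open subset of $\R^n$.
Write $K=\R^n\setminus\Omega$ and $\delta(x)=\dist(x,\partial\Omega)$. We
consider two conditions on $\Omega$.

\begin{itemize}
\item[(a)] There is a constant $C$ such that every harmonic $u$ on $\Omega$
with $|u|\le1$ satisfies the \emph{Carleson measure estimate}
\[
\int_{B(x,r)\cap\Omega}|\nabla u|^2\,\delta\,dy\le Cr^d,
\qquad x\in\partial\Omega,\ r>0.
\]
\item[(b)] For each $0<\ve<1$ there is a constant $C_\ve$ such that every such
$u$ has an \emph{$\ve$-approximation}: a function
$g\in W^{1,1}_{\rm loc}(\Omega)$ with $\|u-g\|_\infty<\ve$ and
\[
\int_{B(x,r)\cap\Omega}|\nabla g|\,dy\le C_\ve r^d,
\qquad x\in\partial\Omega,\ r>0.
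\]
\end{itemize}

Condition (b) originates with Varopoulos [Va]. It was established for the half
plane by Garnett [Ga1] and for Lipschitz domains by Dahlberg [Da]. The later
theory uses two nondegeneracy hypotheses. The \emph{corkscrew condition} asks
for a constant $c>0$ such that
\begin{equation}\label{cork}
\Omega\cap B(x,r)\ \text{contains a ball of radius }cr,
\qquad x\in\partial\Omega,\ 0<r<\diam\partial\Omega.
\end{equation}
For the second we need some notation. Our cubes are closed and parallel to the
axes, and when a cube is used as a domain its interior is meant. The cube $Q$
has center $x_Q$, side $\ell(Q)$ and concentric dilates $\lambda Q$. Let
$\capa(F,G)$ be the infimum of $\int|\nabla\varphi|^2$ over
$\varphi\in C_c^\infty(G)$ with $\varphi\ge1$ on $F$, and put
\[
\gamma(Q)=\ell(Q)^{1-d}\capa(K\cap Q,2Q).
\]
The \emph{capacity density condition} asks for a constant $c>0$ such that
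\begin{equation}\label{cdc}
\gamma(Q)\ge c,\qquad x_Q\in\partial\Omega,\ \ell(Q)<\diam\partial\Omega.
\end{equation}

Suppose \eqref{cork} holds and $\partial\Omega$ is $d$-Ahlfors regular. By
theorems of Hofmann, Martell and Mayboroda [HMM] and of Garnett, Mourgoglou and
Tolsa [GMT], each of (a) and (b) is then equivalent to the uniform
rectifiability of $\partial\Omega$. Garnett [Ga2] replaced Ahlfors regularity by
\eqref{cdc}. He proved that for a domain with both \eqref{cork} and \eqref{cdc},
each of (a) and (b) is equivalent to the existence of a subdomain whose boundary
is uniformly rectifiable and contains $\partial\Omega$, and also to a packing
condition for harmonic measure. Azzam [Az] has related results for corkscrew
domains with lower content regular boundary, and [BPTT] and [CHM] treat general
elliptic operators when the boundary is Ahlfors regular. To our knowledge
neither hypothesis has been removed from Garnett's theorem.

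\begin{theorem}\label{thm1}
Let $\Omega\subset\R^{d+1}$, $d\ge1$, be open.

\smallskip\noindent{\bf A.} If {\rm(b)} holds, then {\rm(a)} holds.

\smallskip\noindent{\bf B.} Conversely, if {\rm(a)} holds and $\Omega$
satisfies at least one of \eqref{cork} and \eqref{cdc}, then {\rm(b)} holds.
\end{theorem}

Without the corkscrew condition, one subdomain has to be replaced by a family
of them. A bounded domain $D$ is \emph{chord-arc} if $D$ and its exterior
satisfy the corkscrew condition, $D$ satisfies the Harnack chain condition, and
$\partial D$ is $d$-Ahlfors regular. It is \emph{$C$-chord-arc} if the constants
in these conditions are controlled by $C$.

\begin{theorem}\label{thm2}
Let $\Omega\subset\R^{d+1}$, $d\ge1$, be open.

\smallskip\noindent{\bf A.} Suppose there is $C$ such that for every ball $B$ of
radius $r$, the set $\Omega\cap B$ is covered by $C$-chord-arc domains
$D_j\subset\Omega$ with $\sum_j(\diam D_j)^d\le Cr^d$. Then {\rm(a)} and
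{\rm(b)} hold.

\smallskip\noindent{\bf B.} Conversely, such coverings exist if $\Omega$
satisfies \eqref{cdc} and either {\rm(a)} or {\rm(b)}.
\end{theorem}

Part B may be compared with Jones's decomposition of a rectifiable simply
connected plane domain into Lipschitz domains [Jo], and with its analogues in
[Kr].

Both theorems come from a characterization of (b) valid for every open set.
Since (b) is unchanged when a discrete set is deleted from $\Omega$, the usual
Whitney cubes are not suitable for this purpose. Fix a small $\beta>0$. In the
spirit of the negligible sets of Molchanov and of Maz'ya and Shubin [MS], call a
dyadic cube $Q$ \emph{thin} if $\gamma(5Q)\le\beta$, and \emph{thick} otherwise.
A \emph{Whitney cube} will be a thin cube $W$ whose dyadic parent $\widehat W$
is thick. Let $\cW$ be the set of these cubes. They may meet $K$, and one may
contain another. For a ball $B$ of radius $r$ let
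\[
\cW(B)=\{W\in\cW: x_W\in B,\ \ell(W)\le r\}.
\]
Numbers $c_W\ge0$ form a \emph{Carleson sequence} if
$\sum_{\cW(B)}c_W\ell(W)^d\le Cr^d$ for all $B$. A subset of $\cW$ is a
\emph{Carleson family} if its indicator function is a Carleson sequence.

Let $L\ge10n$ and $\alpha>0$, and let $Z$ be an open half space or an open slab
between two parallel hyperplanes. We say that $W\in\cW$ is
\emph{$\alpha$-adapted} to $Z$ if $x_W\in Z$ and if every dyadic cube
$P\subset B(x_W,\ell(W)/\alpha)$ with $\ell(P)\ge\alpha\ell(W)$ is
\begin{equation}\label{adapt}
\text{thick when }3P\cap\partial Z\ne\emptyset,\qquad
\text{and thin when }B(x_P,L\ell(P))\subset Z.
\end{equation}
We call $W$ \emph{$\alpha$-flat} if it is $\alpha$-adapted to a half space.

The next three conditions depend on $\beta$, as do their constants. The first is
a form of (a), the second is a form of the packing condition in [Ga2], and the
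third mentions only geometry and capacity.

\begin{itemize}
\item[(a$^*$)] Uniformly over harmonic $u$ on $\Omega$ with $|u|\le1$, the
numbers
\[
\osc(u,W)^2=\ell(W)^{-2n}\int_{W\cap\Omega}\int_{W\cap\Omega}
|u(x)-u(y)|^2\,dx\,dy
\]
form a Carleson sequence.

\item[(c)] There are $M\ge10$, $\tau>0$ and $C$ with the following property. Let
$B$ have radius $r$, and let $W_1,\dots,W_N\in\cW(B)$ have nonincreasing sides.
Let $\psi_j(x)$ be the probability that Brownian motion from $x$ meets
$F_j=\bigcup_{k>j}MW_k$ no later than it meets $K$. If
$\fint_{W_j\cap\Omega}\psi_j\le\tau$ for all $j$, then
$\sum_j\ell(W_j)^d\le Cr^d$.

\item[(d)] There is $L\ge10n$ such that:
\begin{itemize}
\item[(d1)] $\sum_{W\in\cF}\ell(W)^d\le Cr^d$ whenever $B$ has radius $r$,
$\cF\subset\cW(B)$, and the cubes $LW$, $W\in\cF$, are disjoint;
\item[(d2)] for each $\alpha>0$, the Whitney cubes that are not $\alpha$-flat
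form a Carleson family;
\item[(d3)] the capacities $\gamma(W)$ form a Carleson sequence.
\end{itemize}
\end{itemize}

Finally, for a bounded domain $D$ and $x\in D\cap\Omega$ let
\[
w_D(x)=\omega(x,D\cap\partial\Omega,D\cap\Omega)
\]
be the probability that Brownian motion from $x$ meets $K$ before leaving $D$.
Write $\Per$ for perimeter.

\begin{itemize}
\item[(e)] For each $\eta>0$ there is $C$ such that for every ball $B$ of radius
$r$ there are $C$-chord-arc domains $D_j$ and Borel sets $Y_j\subset D_j$ with
\[
\Omega\cap B\subset\bigcup_jY_j,\qquad w_{D_j}\le\eta\ \text{ on }Y_j\cap\Omega,
\]
and $\sum_j\bigl((\diam D_j)^d+\Per(Y_j)\bigr)\le Cr^d$.
\end{itemize}

\begin{theorem}\label{thm3}
For every open set $\Omega\subset\R^{d+1}$, $d\ge1$, the following are
equivalent:
\begin{enumerate}
\item {\rm(b)} holds;
\item {\rm(a$^*$)} holds for all sufficiently small $\beta$;
\item {\rm(c)} holds for all sufficiently small $\beta$;
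\item {\rm(d)} holds for all sufficiently small $\beta$;
\item {\rm(e)} holds.
\end{enumerate}
\end{theorem}

Three examples explain the form of these statements.

\emph{Part B of Theorem \ref{thm1} needs a hypothesis.} Let $\Omega_0$ be the
complement of a $d$-Ahlfors regular self-similar Cantor set, so that (b) fails
for $\Omega_0$ by [GMT]. Obtain $\Omega$ by deleting a locally finite subset of
$\Omega_0$, so dense that $\delta(x)\le e^{-|x|}\dist(x,\partial\Omega_0)^2$.
Points are removable for bounded harmonic functions and for bounded $W^{1,1}$
functions. Hence (b) still fails, whereas $|\nabla u|^2\delta\le Ce^{-|x|}$
gives (a). This is why Theorem \ref{thm3} has (a$^*$) in place of (a). We do not
characterize (a) itself when \eqref{cork} and \eqref{cdc} both fail.

\emph{Under \eqref{cdc} alone, {\rm(a)} and {\rm(b)} do not place
$\partial\Omega$ in a uniformly rectifiable set when $d\ge2$.} For $k\ge1$
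divide $Q_k=[2^{-k},2^{1-k}]\times[0,2^{-k}]^d$ into cubes of side $4^{-k}$. Let
$\Gamma_k$ be the union of their edges and let $t_k=2^{-10nk}$. Let $\Omega$ be
the union, over $k$, of the open cubes of side $2t_k$ centered on
$\Gamma_k\cap t_k\Z^n$. This connected network of thin tubes satisfies
\eqref{cdc}. The $d$-th powers of the sides used at stage $k$ sum to at most
$C2^{kn}t_k^{d-1}\le C2^{-k}4^{-kd}$, and a ball of radius less than $4^{-k}$
near $Q_k$ meets boundedly many tubes. So Part A of Theorem \ref{thm2} applies.
But $\partial\Omega$ is $C4^{-k}$-dense in $Q_k$, so it lies in no $d$-Ahlfors
regular set. (For the role of the corkscrew condition in the Ahlfors regular
case, see [CHM].)

\emph{The same is true under \eqref{cork} alone, for all $d\ge1$.} In each $Q_k$
take the vertices of the $k$-th stage of a corner Cantor set of fixed dimension
in $(d,d+1)$. Let $K$ consist of these points and the origin. Then \eqref{cork}
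holds, every bounded harmonic function on $\Omega$ is constant, and $K$ lies in
no $d$-Ahlfors regular set.

\smallskip
Section 2 proves that (e) implies (a) and (b), and Section 3 collects three
lemmas on capacity. Section 4 derives (c). Section 5 builds chord-arc domains
out of flat cubes. Section 6 uses (c) to construct one Green potential which is
large near most Whitney cubes, and shows that it is nearly piecewise linear at
most of them. Section 7 deduces (d), and Section 8 completes the proofs. The
implications are
\[
\begin{gathered}
\text{(b), or (a$^*$), or (a) with one of \eqref{cork}, \eqref{cdc}}\\
\Downarrow\\
\text{(c)}\ \Longrightarrow\ \text{(d)}\ \Longrightarrow\
\text{(e) and (a$^*$)}\ \Longrightarrow\ \text{(a) and (b)}.
\end{gathered}
\]

The theorems of [Ga2] are not used, but several ideas are borrowed. Testing (a)
and (b) on boundary data with disjoint supports comes from [GMT] and [Ga2].
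Obtaining flatness from a weighted bound for the Hessian of a Green function
comes from [LV] and [HLMN], and [DM] contains related compactness arguments. The
distance function of a tree is due to David and Semmes [DS1], and the use of
chord-arc domains attached to trees follows [HMM]. Condition (d3) is modeled on
Wiener criteria for minimal thinness [AE].

The letters $C$ and $c$ denote positive constants that may change from line to
line. They never depend on the ball, tree or function under discussion. We
always take $\beta$ smaller than a dimensional constant. Parameters are fixed in
the order $\eta$, $\beta$, $M$ and $\tau$, $L$, $\theta$, $\alpha$, $\zeta$. The
ball $B$ always has radius $r$, $\delta_D=\dist(\cdot,\partial D)$, and ``q.e.''
means outside a polar set.

\section{Proof that (e) implies (a) and (b), and of Theorem 1.2 Part A}

We use two known facts about a chord-arc domain $D\subset\R^{d+1}$, $d\ge1$,
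with constants depending only on the chord-arc constant. First, harmonic measure
is $A_\infty$ with respect to $\HH^d$ on $\partial D$ ([DJ], [Se]). Second, as a
consequence, $D$ satisfies (b) ([BPTT, Theorem 1.1]; see also [HMM]). The next
lemma is also standard.

\begin{lemma}\label{sub}
If $D$ is chord-arc and $v$ is subharmonic on $D$ with $|v|\le1$, then
$\int_D\delta_D\,d\Delta v\le C(\diam D)^d$.
\end{lemma}

\begin{proof}
Take dyadic surface cubes $S\subset\partial D$, with corkscrew points $p_S$ and
with Whitney regions $R_S$ covering $D$. Put $m_S=\ell(S)^{1-d}\Delta v(R_S)$,
and let $\omega$ be harmonic measure for a central point of $D$. The Riesz
decomposition gives $\int G_D(p_S,\cdot)\,d\Delta v\le2$. By the Green function
and change of pole estimates of [JK],
\[
G_D(p_S,y)\ge c\,\ell(S')^{1-d}\omega(S')/\omega(S),\qquad
y\in R_{S'},\ S'\subset S.
\]
So $\sum_{S'\subset S}m_{S'}\chi_{S'}$ has $\omega$-mean at most $C$ on $S$. By
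the $A_\infty$ property it is bounded by a constant on a subset of $S$ of
measure at least $\HH^d(S)/2$. The John--Nirenberg lemma for Carleson sequences
[DS2, Lemma IV.1.12] now gives $\sum m_S\ell(S)^d\le C(\diam D)^d$.
\end{proof}

Assume (e), and let $u$ be harmonic on $\Omega$ with $|u|\le1$.

\smallskip\noindent{\bf Proof of (a).}
Let $D$ be chord-arc. The function $\max(u^2-3w_D,-1)$ is bounded and
subharmonic on $D\cap\Omega$, and it tends to $-1$ at q.e.\ point of
$D\cap\partial\Omega$. Extended by $-1$, it therefore agrees q.e.\ with a
subharmonic function on $D$. Its Laplacian is $2|\nabla u|^2$ where $w_D<1/3$,
so Lemma \ref{sub} gives
\begin{equation}\label{cmeD}
\int_{\{x\in D\cap\Omega:\ w_D<1/3\}}|\nabla u|^2\,\delta_D\le C(\diam D)^d.
\end{equation}
Let $X=\{x\in D\cap\Omega:\delta_D(x)<\delta(x)/4\}$. We claim that
\begin{equation}\label{cmeX}
\int_X|\nabla u|^2\,\delta\le C\int_X\frac{dx}{\delta(x)}\le C(\diam D)^d.
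\end{equation}
The part of $X$ where $\delta\ge\diam D$ is bounded using the volume of $D$. On
the rest, $\HH^d(\partial D\cap B(x,\delta(x)/2))\ge c\,\delta(x)^d$, and
Fubini's theorem gives the bound $C\HH^d(\partial D)$. Now use (e) with
$\eta=1/4$, and sum \eqref{cmeD} and \eqref{cmeX} over the $D_j$.

\smallskip\noindent{\bf Proof of (b).}
Take $\eta=\ve/8$. Solve the Dirichlet problem with data $u\chi_\Omega$ on an
exhaustion of $D_j$ by relatively compact subdomains, and pass to a
subsequential limit. This gives a harmonic function $h_j$ on $D_j$ with
$|h_j|\le1$ and $|u-h_j|\le2w_{D_j}$ on $D_j\cap\Omega$. Let $g_j$ be an
$\ve/4$-approximation of $h_j$. The total variation of $g_j\chi_{Y_j}$ on $\R^n$
is at most $C((\diam D_j)^d+\Per(Y_j))$. Redefining a function bounded by $2$ to
be $g_j$ on $Y_j$ increases its total variation by at most a constant times the
same quantity. Set $g_B(x)=g_j(x)$, where $j$ is the first index with
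$x\in Y_j$. By lower semicontinuity of the variation,
\[
|u-g_B|\le\ve/2\ \text{ a.e.\ on }\Omega\cap B,\qquad
|\nabla g_B|(\Omega\cap B)\le Cr^d.
\]

We need one function that works for all balls. Let $g$ minimize the total
variation on $\Omega\cap B(0,R)$ subject to $|u-g|\le\ve/2$. If
$2B\subset B(0,R)$, comparison with $g_{2B}\chi_B+g\chi_{B^c}$ gives
$|\nabla g|(\Omega\cap B)\le Cr^d$. Letting $R\to\infty$ along a subsequence, we
obtain $g$ with this bound for every $B$. Finally let $\phi$ be a radial
mollifier supported in the unit ball, and let $t$ be smooth on $\Omega$ with
$0<t\le\delta/2$ and $|\nabla t|\le1/2$. The function
$\tilde g(x)=(g*\phi_{t(x)})(x)$ is smooth, and $|u-\tilde g|\le\ve/2$ by the
mean value property. Since the maps $x\mapsto x+t(x)y$, $|y|\le1$, are uniformly
bi-Lipschitz, $\int_{\Omega\cap B}|\nabla\tilde g|\le C|\nabla g|(\Omega\cap2B)$
for $B$ centered on $\partial\Omega$. This proves (b).

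\smallskip
Part A of Theorem \ref{thm2} is the case $Y_j=D_j\subset\Omega$, in which
$w_{D_j}=0$.

\section{Three lemmas on capacity}

For a cube $Q$ of side $\ell$, let $U_Q$ be the capacitary potential of $K\cap Q$
in $2Q$, extended by zero. It is the probability of meeting $K\cap Q$ before
leaving $2Q$. It is also the Green potential of a measure $\nu_Q$ on $K\cap Q$,
with $\|\nu_Q\|=\int|\nabla U_Q|^2=\gamma(Q)\ell^{d-1}$. The usual estimates for
the Green function of a cube give
\begin{equation}\label{pot}
\inf_QU_Q\ge c\,\gamma(Q),\qquad
\ell^{-1}\int U_Q+\int|\nabla U_Q|\le C\gamma(Q)\ell^d.
\end{equation}
In particular $|K\cap Q|\le C\gamma(Q)|Q|$. Also $\gamma(Q)\le C_R\gamma(Q')$ if
$Q\subset Q'$ and $\ell(Q')\le R\ell(Q)$. All of this section applies to an
arbitrary closed set $K$.

\begin{lemma}\label{opa}
Let $v\ge0$ be a bounded quasicontinuous function in $W^{1,2}(2Q)$ which
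vanishes q.e.\ on $K\cap Q$, and suppose $\Delta v$ is a finite measure. Then
\[
\gamma(Q)\,\ell(Q)^{d-1}\fint_Qv\le C|\Delta v|(2Q).
\]
\end{lemma}

\begin{proof}
Write $v=h-G_{2Q}\Delta v$, where $h\ge0$ is harmonic. Integration against
$\nu_Q$ gives $\int h\,d\nu_Q=\int U_Q\,d\Delta v\le|\Delta v|(2Q)$. By Harnack's
inequality, $\fint_Qv\le C\inf_Qh+C\ell(Q)^{1-d}|\Delta v|(2Q)$. Since
$\gamma(Q)\le C$, the lemma follows.
\end{proof}

\begin{lemma}\label{mean}
Let $0\le v\le1$ be superharmonic on $\Omega$ and zero on $K$. For each $t>0$
and a.e.\ $z$ with $B(z,t)\subset Q$,
\[
v(z)\ge\fint_{B(z,t)}v-U_Q(z).
\]
\end{lemma}

\begin{proof}
On $K$ we have $U_Q=1$ a.e.\ in $Q$. For $z\in\Omega$ and $t'<t$, stop Brownian
motion on $K\cup\partial B(z,t')$. It meets $K$ with probability at most
$U_Q(z)$, so $v(z)\ge\fint_{\partial B(z,t')}v-U_Q(z)$. Now average over $t'$.
\end{proof}

\begin{lemma}\label{thin}
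There is $m=m(n)$ with the following property. If $Q$ is thin and $Q'\subset3Q$
is a dyadic cube of the same side, then $Q'$ contains a thin cube of side
$2^{-m}\ell(Q)$.
\end{lemma}

\begin{proof}
Assume $\ell(Q)=1$ and $m\ge4$. As $P$ ranges over the dyadic subcubes of $Q'$
of side $2^{-m}$, the mean of $\nu_{5Q}(10P)$ is at most $C2^{-mn}\beta$, and the
mean of $\fint_{5P}U_{5Q}$ is at most $C\beta$. So for some $P$ we have both
$\nu_{5Q}(10P)\le C2^{-mn}\beta$ and $\fint_{5P}U_{5Q}\le1/2$. Lemma \ref{opa},
applied to $1-U_{5Q}$ and the cube $5P$, gives $\gamma(5P)\le C4^{-m}\beta$.
\end{proof}

\section{Proof of the packing condition (c)}

\begin{lemma}\label{dip}
For each $\kappa>0$ there are $c_1>0$ and $M\ge10$, depending only on $n$,
$\beta$ and $\kappa$, with the following property. For each $W\in\cW$ there is a
continuous function $\Phi$ on $\R^n$, harmonic on $\Omega$ and vanishing at
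infinity, such that $|\Phi|\le1$, $|\Phi|\le c_1/8$ outside $MW$, and
\begin{equation}\label{pairs}
\bigl|\{(x,y)\in W\times W:|\Phi(x)-\Phi(y)|\le c_1\}\bigr|\le\kappa|W|^2.
\end{equation}
\end{lemma}

\begin{proof}
Assume $\ell(W)=1$, and let $\Gamma$ be the Newtonian or logarithmic kernel.
Since $\widehat W$ is thick, Lusin's theorem and the continuity principle give a
restriction $\nu$ of $\nu_{5\widehat W}$ with $\|\nu\|\ge c\beta$ and
$\Gamma*\nu$ continuous. Its Green potential is at most $1$, so
$\sup_y\nu(B(y,t))\to0$ as $t\to0$, at a rate depending only on $n$. Fix $t$ so
small that every ball of radius $5t$ carries at most half of $\nu$, and a ball
of radius $t$ has volume at most $\kappa/8$. There are then two closed balls of
radius $t$, at distance at least $t$ from each other, each of mass at least
$c(\beta,t)$. Let $\nu_1,\nu_2$ be the restrictions of $\nu$ to these balls,
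normalized to have mass one, and put $\Phi=c\,\Gamma*(\nu_1-\nu_2)$. It is
continuous, and for a suitable $c=c(\beta,t)$ we have $|\Phi|\le1$ and
$|\Phi(x)|\le C|x-x_W|^{-d}$.

Suppose no $c_1$ gave \eqref{pairs}. Take a sequence of counterexamples along
which the balls and the measures converge. The limit function is harmonic on the
connected complement of the two limit balls, and it is not constant there, since
its flux around each ball is nonzero. So its level sets there have measure zero.
The convergence is locally uniform off the two balls, and we have a
contradiction. Having fixed $c_1$, choose $M$ large.
\end{proof}

Let $\kappa$ be small, take $c_1$ and $M$ from the lemma, and put
$\tau=\kappa c_1/8$. Let $W_j$, $F_j$ and $\psi_j$ satisfy the hypothesis of (c).
Write $\ell_j=\ell(W_j)$, and let $\Phi_j$ be the function given by the lemma.
All the $W_j$ lie in one ball $B^*$ of radius $Cr$ centered on $\partial\Omega$.
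The sets
\[
E_j=(\partial\Omega\cap MW_j)\setminus F_j
\]
are disjoint. Put $u_j(x)=\int_{E_j}\Phi_j\,d\omega(x,\cdot,\Omega)$ and
$u=\sum_j\pm u_j$, with independent random signs. Then $|u|\le1$. Since $\Phi_j$
is the integral of its boundary values against harmonic measure,
$|u_j-\Phi_j|\le c_1/8+\psi_j$ on $\Omega$. By \eqref{pairs} and Chebyshev's
inequality,
\begin{equation}\label{sep}
|u_j(x)-u_j(y)|\ge c_1/2
\end{equation}
for all $(x,y)\in(W_j\cap\Omega)^2$ outside a set of measure $3\kappa|W_j|^2$.

\smallskip\noindent{\bf Case I: (a$^*$) holds.}
By orthogonality of the signs and \eqref{sep},
$\mathbb E\osc(u,W_j)^2\ge\osc(u_j,W_j)^2\ge c$. Hence $\sum\ell_j^d\le Cr^d$.

\smallskip\noindent{\bf Case II: (a) holds, with \eqref{cork} or \eqref{cdc}.}
If $\beta$ is small enough, each thin cube $W$ contains a ball of radius
$c_0\ell(W)$ lying in $\Omega$. Indeed, a ball of radius $\ell(W)/8$ in $W$ that
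misses $\partial\Omega$ lies in $\Omega$, since $|K\cap W|\le C\beta|W|$. If
there is no such ball, then $\diam\partial\Omega\ge\ell(W)/4$, and
$\partial\Omega$ has a point within $\ell(W)/8$ of $x_W$. In that case
\eqref{cork} supplies the ball, while \eqref{cdc} contradicts thinness.

Let $2B_j\subset W_j\cap\Omega$ be such a ball, and take $\kappa$ small in terms
of $c_0$. By \eqref{sep} and Poincar\'e's inequality,
$\int_{B_j}|\nabla u_j|^2\delta\ge c\ell_j^d$. Therefore
\[
\sum_j\ell_j^d\le C\int_{\Omega\cap B^*}\sum_j|\nabla u_j|^2\delta
=C\,\mathbb E\int_{\Omega\cap B^*}|\nabla u|^2\delta\le Cr^d.
\]

\smallskip\noindent{\bf Case III: (b) holds.}
We use the elementary inequality
\begin{equation}\label{seg}
\fint_W\fint_W\Bigl(\int_{[x,y]}f\,ds\Bigr)dx\,dy\le C\ell(W)^{-d}\int_Wf,
\qquad f\ge0.
\end{equation}
Let $X_j=(K\cup F_j)\cap W_j$. On $W_j\cap\Omega$, the capacitary potential of
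$X_j$ in $2W_j$ is at most $U_{5W_j}+\psi_j$. By \eqref{pot},
$\capa(X_j,2W_j)\le C(\beta+\tau)\ell_j^{d-1}$. Let $\varphi$ be a test function
realizing this bound. If $[x,y]$ meets $X_j$, then
$|\varphi(x)|+\int_{[x,y]}|\nabla\varphi|\ge1$. By \eqref{seg}, the proportion of
pairs in $W_j\times W_j$ for which this happens is at most
$C(\beta+\tau)^{1/2}$. So at least half of all pairs satisfy both \eqref{sep}
and $[x,y]\subset W_j\setminus X_j$.

For such a pair, $|u(x)-u(y)|\ge c_1/2$ with probability at least $1/2$, as one
sees by reversing the $j$-th sign. Let $g$ be a $c_1/8$-approximation of $u$.
For almost every such pair we then have $\int_{[x,y]}|\nabla g|\ge c_1/4$ with
probability at least $1/2$. By \eqref{seg},
\[
\ell_j^d\le C\,\mathbb E\int_{W_j\setminus X_j}|\nabla g|.
\]
The sets $W_j\setminus X_j$ are disjoint subsets of $\Omega\cap B^*$. So
$\sum\ell_j^d\le Cr^d$, and (c) holds in all three cases.

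\section{Trees and chord-arc domains}

In this section we assume only (d1). Put $\Lambda=200L$, and let $\alpha$ be
small. Constants without a subscript depend only on $n$ and $L$.

Let $W$ have side $\ell$ and be $\alpha$-adapted to $Z$. Applying \eqref{adapt}
to $W$ and $\widehat W$ gives $3W\subset Z$ and $\dist(x_W,\partial Z)\le3L\ell$.
Suppose that $y\in Z$, $|y-x_W|\le\ell/(10n\alpha)$ and
$h=\dist(y,\partial Z)\ge4L\alpha\ell$. Then
\begin{equation}\label{cover}
y\in W'\ \text{ for some }W'\in\cW\text{ with }3W'\subset Z\text{ and }
\frac h{4L}<\ell(W')\le h.
\end{equation}
Indeed, in a nested sequence of dyadic cubes containing $y$, the one with side
in $(h/4L,h/2L]$ is thin, and the one with side in $(h,2h]$ is thick.

We write ``flat'' for ``$\alpha$-flat''. For each flat $W$ fix a half space
$H_W$ to which it is adapted. Let $a_W$ be the signed distance to
$\partial H_W$, positive in $H_W$, and let $e_W=\nabla a_W$. Two cubes are
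\emph{$R$-close} if the ratio of their sides lies in $[1/R,R]$, and the distance
between their centers is at most $R$ times the sum of their sides.

\begin{lemma}\label{align}
Let $W,W'$ be flat and $\Lambda^6$-close, with any admissible choice of half
spaces. Then either
\begin{equation}\label{aligned}
|a_W(y)-a_{W'}(y)|\le C\alpha\bigl(\ell(W)+|y-x_W|\bigr),\qquad y\in\R^n,
\end{equation}
or else $|e_W+e_{W'}|\le C\alpha$ and $x_{W'}\notin H_W$.
\end{lemma}

\begin{proof}
Assume $\ell(W)=1$. On the disc $\partial H_{W'}\cap B(x_W,c/\alpha)$ we have
$a_W\le C\alpha$, since otherwise \eqref{adapt} would make some cube both thick
and thin. At the center of the disc $a_W\ge-C$. So the gradient of $a_W$ along
the disc is $O(\alpha)$, and $e_W=\pm e_{W'}+O(\alpha)$. On $B(x_W,C)$ it follows
that $a_W=\pm a_{W'}+b+O(\alpha)$, with a constant $b\le C\alpha$. If the sign is
$+$, exchanging $W$ and $W'$ gives $b\ge-C\alpha$, and \eqref{aligned} follows.
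If the sign is $-$, then $a_W(x_{W'})\le-\ell(W')+C\alpha<0$.
\end{proof}

In the first case we say that $W$ and $W'$ are \emph{aligned}. A \emph{child} of
a flat cube $W$ is a Whitney cube $W'\subset H_W$ with
\[
\ell(W)/\Lambda\le\ell(W')\le\ell(W)/2,\qquad|x_{W'}-x_W|\le\Lambda\ell(W).
\]
A flat child of $W$ is aligned with $W$. A \emph{chain} is a sequence of flat
cubes, each a child of the next. A \emph{tree} with top $T$ is a family $\cT$ of
flat cubes, of side at most $\ell(T)$, in which every $W\ne T$ is a child of a
designated member of $\cT$. So each member is joined to $T$ by a designated
chain, and its center is within $2\Lambda\ell(T)$ of $x_T$.

Take a $\Lambda^6$-close pair, one cube from each of two chains, and replace the
smaller cube by its successor. The new pair is again $\Lambda^6$-close, and by
Lemma \ref{align}
\begin{equation}\label{step}
\text{the new pair is aligned if and only if the old pair is.}
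\end{equation}
Within one tree this process ends at the pair $(T,T)$. Hence any two
$\Lambda^6$-close members of a tree are aligned.

For a tree $\cT$ define the $1$-Lipschitz function
\[
q(x)=\inf_{W\in\cT}\bigl(|x-x_W|+\ell(W)\bigr).
\]
If $q(x)\le t$ and $0<t<\ell(T)$, then by following a chain we find
$W=W(x,t)\in\cT$ with $t\le\ell(W)\le\Lambda t$ and $|x-x_W|\le3\Lambda\ell(W)$.
For $t\ge\ell(T)$ put $W(x,t)=T$.

\begin{proposition}\label{dom}
Let $\theta$ be small, and let $\alpha$ be small in terms of $\theta$. For every
tree $\cT$ with top $T$ there is a chord-arc domain $D$, with constant
independent of $\cT$ and with $\diam D\le C\ell(T)/\theta$, such that:
\begin{itemize}
\item[(i)] for each $W\in\cT$, inside the ball $B(x_W,\Lambda^3\ell(W))$,
\[
\{a_W>C\theta\ell(W)\}\subset D\subset\{a_W>-C\theta\ell(W)\};
\]
\item[(ii)] for each $x\in D$, $q(x)>0$ and $a_{W(x,q(x))}(x)\ge\theta q(x)/2$.
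\end{itemize}
\end{proposition}

\begin{proof}
Assume $\ell(T)=1$. Let $B(z,1/\theta)\subset H_T$ be tangent to $\partial H_T$
at the point nearest $x_T$, and put $a_*(x)=1/\theta-|x-z|$. Then $a_*\le a_T$
everywhere, and $a_*-a_T$ and its gradient are $O(\theta)$ on $B(x_T,C)$. Take a
smooth partition of unity $\{\varphi_i\}$ on $\{q>0\}$ with bounded overlap, with
$\varphi_i$ supported in $B(x_i,q(x_i)/10)$ and $|\nabla\varphi_i|\le C/q(x_i)$.
Let $f_i=a_{W(x_i,q(x_i))}$ if $q(x_i)<1$, and $f_i=a_*$ otherwise. Define
\[
F=\sum_i\varphi_if_i-\theta q,\qquad D=\{F>0\},
\]
with $F=0$ on $\{q=0\}$. Since $|F|\le Cq$, the function $F$ is continuous. Where
$q\ge2$ we have $F=a_*-\theta q$, which gives the bound on $\diam D$.

Let $W\in\cT$, $y\in B(x_W,\Lambda^3\ell(W))$ and $\varphi_i(y)\ne0$. The chain
from $W(x_i,q(x_i))$ contains a cube $\Lambda^6$-close to $W$. Summing
\eqref{aligned} along the chain gives $|f_i(y)-a_W(y)|\le C\alpha\ell(W)$ if
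$q(x_i)<1$. If $q(x_i)\ge1$, then $\ell(W)\ge c$ and the same holds with $\theta$
in place of $\alpha$. If $q(y)=0$, the chains from $W(y,t)$, $t\to0$, give
$|a_W(y)|\le C\alpha\ell(W)$. Thus
\begin{equation}\label{Fa}
|F-a_W|\le C\theta\ell(W)\quad\text{on }B(x_W,\Lambda^3\ell(W)),
\end{equation}
which proves (i). Since $a_*\le a_T$, alignment also gives
$f_i(x)\le a_{W(x,q(x))}(x)+C\alpha q(x)$ whenever $\varphi_i(x)\ne0$. This
proves (ii).

Let $\xi\in\partial D$ and $0<t\le1$. We claim there is a unit vector $e$ with
\begin{equation}\label{reif}
|F(y)-e\cdot(y-\xi)|\le C\theta t,\qquad y\in B(\xi,t).
\end{equation}
If $t>q(\xi)/2$, use \eqref{Fa} for $W(\xi,2t)$. If $t\le q(\xi)/2$, then in fact
$|\nabla F-e|\le C\theta$ a.e.\ on $B(\xi,t)$. This follows from alignment when
$q(\xi)\le4$. When $q(\xi)>4$ it follows from $F=a_*-\theta q$ and
$|\xi-z|\ge1/\theta-C$. In particular $\partial D\cap B(\xi,t)$ lies on a
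Lipschitz graph when $t\le q(\xi)/2$.

So $D$ is Reifenberg flat at scales below $1$. Both corkscrew conditions follow
from \eqref{reif}, and so does the lower bound
$\HH^d(\partial D\cap B(\xi,t))\ge ct^d$, by projection. Harnack chains are
obtained as in [KT, Theorem 3.1]. By \eqref{reif}, moving $x$ a distance
$\delta_D(x)$ in the direction $e$ nearly doubles $\delta_D(x)$. We move two
given points in this way until their depths are comparable to their mutual
distance, and then join them by a segment. If they first reach depth comparable
to $1$, we use the concave function $F_*=a_*-\theta|\cdot-x_T|$. It satisfies
$|F-F_*|\le C\theta$, and hence $F_*\ge\delta_D/2-C\theta$ on $D$. So the segment
between the two points again stays at depth at least $c$.

It remains to bound $\HH^d(\partial D\cap B(\xi,t))$ from above when
$q(\xi)/2<t\le1$. Let $0<t_0<t$. Choose points $\xi_i\in\partial D\cap B(\xi,t)$,
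with $t_i=\max(q(\xi_i),t_0)$, so that the balls $B(\xi_i,t_i/50)$ are disjoint
and the balls $B(\xi_i,t_i/10)$ cover $\partial D\cap B(\xi,t)$. By (i), $\xi_i$
is within $C\theta t_i$ of $\partial H_{W(\xi_i,t_i)}$. So \eqref{cover}, with
$h=\theta t_i$, gives a Whitney cube $W_i$ with $\ell(W_i)\ge\theta t_i/4L$ and
$LW_i\subset B(\xi_i,t_i/50)$. By (d1), $\sum t_i^d\le C_\theta t^d$. In each
covering ball that meets $\{q\ge t_0\}$, the boundary is covered by boundedly
many Lipschitz graphs. Each covering ball that meets $\{q=0\}$ has radius
$t_0/10$. Letting $t_0\to0$, we conclude that the parts of
$\partial D\cap B(\xi,t)$ in $\{q>0\}$ and in $\{q=0\}$ both have measure at most
$C_\theta t^d$.
\end{proof}

By (i), if $W\in\cT$ then $2W\subset D$ and $\delta_D\sim\ell(W)$ on $2W$. In
particular the cubes $2W$, $W\in\cT$, have bounded overlap.

To organize flat cubes into trees, let $\pi W$ be a cube given by \eqref{cover}
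at the point $x_W+8L\ell(W)e_W$. Then $2\ell(W)<\ell(\pi W)\le11L\ell(W)$. If
$\pi W$ is flat, it is aligned with $W$, so that $W$ is a child of $\pi W$. Let
$\cS\subset\cW$ contain all the cubes that are not flat. Starting from each
$W\in\cW(B)\setminus\cS$, iterate $\pi$, and stop just before reaching a cube that
lies in $\cS$ or has side greater than $r$. The cubes so obtained form disjoint
trees contained in $\cW(CB)\setminus\cS$. Since $\pi$ is boundedly many to one,
their tops satisfy
\begin{equation}\label{tops}
\sum_T\ell(T)^d\le Cr^d+C\sum_{W\in\cS\cap\cW(CB)}\ell(W)^d.
\end{equation}

\section{A Green potential}

By a \emph{potential} on an open set $\Omega'\subset\Omega$ we mean a function
$V=G_{\Omega'}\mu$, extended by zero, where $\mu\ge0$ has a bounded density with
bounded support. The Green function exists whenever $\cW\ne\emptyset$. The
function $V$ is locally bounded, lies in $W^{1,2}_{\rm loc}(\R^n)$, and vanishes
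q.e.\ off $\Omega'$. Its Laplacian is the balayage of $\mu$ onto
$\partial\Omega'$, minus $\mu$. So $\sigma=|\Delta V|$ satisfies
$\|\sigma\|\le2\|\mu\|$.

\begin{lemma}\label{greedy}
Assume {\rm(c)}. Let $\cF\subset\cW(B)$ be finite. Suppose either that $D=\R^n$,
or that $D$ is a bounded domain with $W\subset D$ and
$\fint_{W\cap\Omega}(1-w_D)\le\tau/2$ for all $W\in\cF$. Then there are a
potential $V$ on $\Omega\cap D$ and a family $\cE\subset\cF$ such that
$\|\sigma\|+\sum_\cE\ell(W)^d\le Cr^d$ and
\begin{equation}\label{nondeg}
\fint_{2MW}V\ge c_2\,\ell(W),\qquad W\in\cF\setminus\cE.
\end{equation}
Here $C$ and $c_2>0$ depend only on $n$ and the constants in {\rm(c)}.
\end{lemma}

\begin{proof}
We go through $\cF$ in order of nonincreasing side and select cubes
$W_1,W_2,\dots$, of sides $\ell_1,\ell_2,\dots$. Let $p_j(W)$ be the probability
that Brownian motion, started uniformly in $W_j\cap\Omega$, meets $MW$ no later
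than it leaves $\Omega\cap D$. Select $W$ if the cubes selected before it
satisfy
\begin{equation}\label{select}
\sum_j\ell_j^d\,p_j(W)\le\frac\tau4\,\ell(W)^d.
\end{equation}
Summing over the selected cubes gives
$\sum_j\ell_j^d\sum_{k>j}p_j(W_k)\le\frac\tau4\sum_k\ell_k^d$. So the indices $j$
with $\sum_{k>j}p_j(W_k)\le\tau/2$ account for at least half of $\sum\ell_j^d$.
The corresponding cubes satisfy the hypothesis of (c), by the assumption on $D$.
Hence $\sum\ell_j^d\le Cr^d$.

Let $\mu_j$ be the uniform measure on $W_j\cap\Omega$ of mass $\ell_j^d$, and put
$\mu=\sum\mu_j$. Let $W$, of side $\ell$, be a cube that was not selected. Apply
Dynkin's formula to a cutoff function which equals $1$ on $MW$ and is supported
in $2MW$. Since \eqref{select} fails, we get
\[
\frac\tau4\,\ell^d\le C\ell^{-2}\int_{2MW}V+\sum_{\ell_j\ge\ell}\mu_j(2MW).
\]
Now $\mu_j(2MW)\le C\ell^n/\ell_j$, and boundedly many $W_j$ of each side
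$\ell_j\ge\ell$ meet $2MW$. So for a large constant $C'$, the terms with
$\ell_j>C'\ell$ sum to at most $\tau\ell^d/8$. Let $\cE$ consist of those
$W\in\cF$ for which $2MW$ meets some $W_j$ with $\ell(W)\le\ell_j\le C'\ell(W)$.
It has the required properties.
\end{proof}

Given a measure $\sigma$, call $W$ \emph{$A$-light} if
$\sigma(B(x_W,t))\le At^d$ for all $t\ge\ell(W)$. The next lemma shows that it is
enough to consider light cubes.

\begin{lemma}\label{jn}
Let $c_W\ge0$ and $A=2\cdot3^dC_1$. Suppose that for every $B$ and every finite
$\cF\subset\cW(B)$ there is a measure $\sigma$ with $\|\sigma\|\le C_1r^d$, such
that the sum of $c_W\ell(W)^d$ over the $A$-light cubes of $\cF$ is at most
$C_2r^d$. Then $c_W$ is a Carleson sequence with constant $2C_2$.
\end{lemma}

\begin{proof}
We may assume that only finitely many $c_W$ are nonzero, so that the Carleson
constant $S$ is finite. By the Vitali covering lemma there are disjoint balls
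$B_i$, of radii $t_i$, such that $\sigma(B_i)>At_i^d$ and every cube of $\cF$
that is not light lies in some $\cW(3B_i)$. Since $\sum(3t_i)^d\le r^d/2$, we
obtain $S\le C_2+S/2$.
\end{proof}

A \emph{model} is a sum $V_0$ of at most two functions
$\lambda\dist(\cdot,\R^n\setminus H)$, where $\lambda>0$ and the open half spaces
$H$ are disjoint. We write $O=\{V_0>0\}$. Every model is convex.

\begin{lemma}\label{model}
Let $V$ be a potential on $\Omega'\subset\Omega$ with $\|\sigma\|\le C_1r^d$. Let
$\cG\subset\cW(B)$ be a finite family of $A$-light cubes, and let $\kappa>0$.
Apart from a subfamily with $\sum\ell(W)^d\le C(n,\beta,A,\kappa,C_1)\,r^d$, every
$W\in\cG$ has a model $V_0$ with the following properties, where $\ell=\ell(W)$.
\begin{itemize}
\item[(i)] $\int_{B(x_W,\ell/\kappa)}|V-V_0|\le\kappa^{n+2}\ell^{n+1}$.
\item[(ii)] Relative to $\Omega'$, each dyadic cube $P\subset B(x_W,\ell/\kappa)$
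with $\ell(P)\ge\kappa\ell$ is thin if $10P\subset O$, and thick if $3P$ meets
$\partial O$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1. Growth.} Let $\phi\ge0$ be a radial mollifier supported in the
unit ball and positive on $\overline B(0,1/2)$. The function
$\phi^*(x)=\int_{|x|}^\infty t\phi(t)\,dt$ is smooth, it is supported in the unit
ball, and $\nabla\phi^*=-x\phi$. Hence
\begin{equation}\label{dt}
\partial_t(V*\phi_t)=t\,\phi^*_t*\Delta V.
\end{equation}
Let $W\in\cG$. Since $\widehat W$ is thick, Lemma \ref{opa} gives
$\fint_{5\widehat W}V\le C\ell(W)$. By \eqref{dt},
$|\partial_t(V*\phi_t)(x_W)|\le C$ for $t\ge\ell(W)$. Now put
\[
s(x)=\min_{W\in\cG}\bigl(|x-x_W|+\ell(W)\bigr).
\]
This function is positive and $1$-Lipschitz, and we conclude that
\begin{equation}\label{growth}
\fint_{B(x,t)}V\le Ct,\qquad\sigma(B(x,t))\le Ct^d,\qquad t\ge s(x).
\end{equation}

\emph{Step 2. A bound for the Hessian.} Choose a smooth function $\rho$ with
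$cs\le\rho\le s/2$ and $|\nabla^k\rho|\le C_ks^{1-k}$. Let
$\widetilde V(x)=(V*\phi_{\rho(x)})(x)$. By \eqref{growth},
$0\le\widetilde V\le Cs$ and $|\nabla\widetilde V|\le C$. When $\Delta\widetilde V$
is expanded by the chain rule, every term contains either $\phi_t*\Delta V$ or a
$t$-derivative of $V*\phi_t$. So \eqref{dt} gives
\[
|\Delta\widetilde V(x)|+s(x)|\nabla\Delta\widetilde V(x)|
\le Cs(x)^{-n}\sigma\bigl(B(x,s(x)/2)\bigr).
\]
The integral of the right side is at most $C\|\sigma\|$. Let $\chi$ be a standard
cutoff function, equal to $1$ on $2B$ and supported in $3B$. Multiply the
identity
\[
2|\nabla^2\widetilde V|^2=\Delta|\nabla\widetilde V|^2
-2\nabla\widetilde V\cdot\nabla\Delta\widetilde V
\]
by $\chi\widetilde V$ and integrate by parts. Since $s\le5r$ on $3B$, we obtain
\[
\int_{2B}\widetilde V|\nabla^2\widetilde V|^2
\le C\int|\Delta(\chi\widetilde V)|+C\int s|\nabla\Delta\widetilde V|\le Cr^d.
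\]
Let $\sigma^*=\sigma+\chi_{2B}\widetilde V|\nabla^2\widetilde V|^2\,dx$. For a
large integer $k$, the sets
\[
N_k(W)=\{x\in B(x_W,k\ell(W)):s(x)\ge\ell(W)/k\},\qquad W\in\cG,
\]
have overlap at most $C_k$, because $s\sim_k\ell(W)$ on $N_k(W)$. So after
discarding a family with $\sum\ell(W)^d\le C_kr^d$, we have
\begin{equation}\label{cheap}
k\ell(W)\le r,\qquad\sigma^*(N_k(W))\le\ell(W)^d/k.
\end{equation}

\emph{Step 3. Compactness.} We claim that \eqref{cheap} implies the existence of
a model with (i) and (ii), if $k=k(n,\beta,A,\kappa)$ is large. If not, there is
a counterexample $V_k$, $s_k$, $\sigma_k$ for each $k$, each with its own open
sets. Normalize so that $W$ is the unit cube. By \eqref{growth} we can pass to a
subsequence along which $V_k\to V_0$ in $L^1_{\rm loc}$ and $s_k\to s_0$ locally
uniformly. We may also assume that the finitely many cubes in (ii) do not depend
on $k$.

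On $\{s_0>0\}$ we have $\sigma_k\to0$ locally, so $V_0$ is harmonic there. By the
mean value property, $\widetilde V_k\to V_0$ in $C^2_{\rm loc}$ on that set, and
\eqref{cheap} gives $V_0|\nabla^2V_0|^2=0$. By \eqref{growth}, $0\le V_0\le Cs_0$
a.e. So $V_0$ is continuous, and it is locally affine on
$O=\{V_0>0\}\subset\{s_0>0\}$. Suppose $V_0$ equals the affine function $a$ on a
component of $O$. That component is open and relatively closed in $\{a>0\}$, so
it equals $\{a>0\}$. Also $V_0$ is not a positive constant, for then Lemma
\ref{opa} would make $\widehat W$ thin for large $k$. Since three half spaces
cannot be disjoint, $V_0$ is a model. It satisfies (i) for large $k$.

If $10P\subset O$, then $\sigma_k(10P)\to0$, and $P$ is thin for large $k$ by
Lemma \ref{opa}. Suppose instead that $y\in3P\cap\partial H$, where
$\lambda\dist(\cdot,\R^n\setminus H)$ is a term of $V_0$. Put
$v_k=\min(V_k/(\lambda\ell(P)),1)$, and define $v_0$ in the same way. There is a
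dimensional constant $c>0$ such that
\[
v_0(z)\le c,\qquad\fint_{B(z,\ell(P)/2)}v_0\ge2c,\qquad
z\in H\cap B(y,c\ell(P)).
\]
Integrate Lemma \ref{mean}, with $Q=5P$, over these $z$ and use \eqref{pot}. For
large $k$, the capacity $\gamma(5P)$ relative to $\Omega'$ exceeds a dimensional
constant, and hence exceeds $\beta$. So (ii) also holds for large $k$, which is a
contradiction.
\end{proof}

\section{Proof that (c) implies (d)}

Assume (c) and put $L=4Mn$.

\smallskip\noindent{\bf Proof of (d1).}
We may assume $\cF$ is finite. Apply Lemma \ref{greedy} with $D=\R^n$. Since
$2MW\supset5\widehat W$, we have $\gamma(2MW)\ge c$. So \eqref{nondeg} and Lemma
\ref{opa} give $\sigma(4MW)\ge c\ell(W)^d$ for $W\in\cF\setminus\cE$. The cubes
$4MW$ are disjoint, and (d1) follows. Thus Section 5 is available.

\smallskip
Inequality \eqref{nondeg} says only that $V$ is large somewhere near $W$. The
cube $W$ may lie on the other side of a wall, where $V$ is negligible. The rest
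of this section deals with that possibility.

\begin{lemma}\label{layer}
For each small $\alpha'>0$, the Whitney cubes that are $\alpha'$-adapted neither
to a half space nor to a slab form a Carleson family.
\end{lemma}

\begin{proof}
We use Lemma \ref{jn}. Let $\cF\subset\cW(B)$ be finite, and let $\kappa<c_2$ be
small in terms of $\alpha'$ and $M$. Apply Lemma \ref{greedy}, with $D=\R^n$, to
all cubes of $\cW(2B)$ of side at least $\kappa\min_\cF\ell(W)$. Then apply Lemma
\ref{model} to the light cubes of $\cF$. Say that a cube is \emph{in range} of $W$
if it is one of those considered in part (ii) of that lemma. Discard the
exceptional cubes of Lemma \ref{model}, the cubes of side greater than
$\kappa r/2$, and the cubes that have a member of $\cE$ in range. The discarded
cubes satisfy $\sum\ell(W)^d\le Cr^d$. It remains to show that every other light
cube $W\in\cF$ is adapted to a half space or a slab.

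By \eqref{nondeg} and Lemma \ref{model}(i),
\begin{equation}\label{meets}
2MW'\cap O\ne\emptyset
\end{equation}
for every Whitney cube $W'$ in range with $2MW'\subset B(x_W,\ell(W)/\kappa)$. In
particular $O\ne\emptyset$. Since $W$ is thin, $3W$ misses $\partial O$. Let $Z$
be the component of $\R^n\setminus\partial O$ containing $W$. It is a half space
or a slab. Lemma \ref{model}(ii) gives the first half of \eqref{adapt}, and also
the second half if $Z\subset O$.

Suppose $Z\cap O=\emptyset$. Call a cube $P$ in range \emph{deep} if
$2MP\subset Z\cap B(x_W,\ell(W)/\kappa)$. By \eqref{meets}, no deep cube is a
Whitney cube. So a deep cube that contains a thin cube in range is itself thin.
By Lemma \ref{thin}, a deep cube of side at least $2^m\kappa\ell(W)$ that touches
a thin cube of the same side is therefore thin.

Let $P$ be as in the second half of \eqref{adapt}, with parameter $\alpha'$. It
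is deep. Fix $t=2^{-km}\ell(W)$, where $k$ is large in terms of $\alpha'$ and $M$;
we take $\kappa\le2^{-(k+1)m}$. By repeated use of Lemma \ref{thin}, $W$ contains
a thin cube of side $t$. Join that cube to $x_P$ by a segment. Since $Z$ is
convex, the segment is at distance at least $\alpha'\ell(W)$ from $\partial Z$. So
all dyadic cubes of side $t$ that meet the segment are deep, and one after
another they are thin. One of them lies in $P$, and so $P$ is thin.
\end{proof}

\noindent{\bf Proof of (d2).}
We may assume that $\alpha$ is as small as Proposition \ref{dom} requires. Take
$\alpha'=\alpha^3$, and call the cubes of Lemma \ref{layer} \emph{wild}. Call $W$
\emph{narrow} if it is neither flat nor wild. Then $W$ is $\alpha'$-adapted to a
slab $Z$ whose width lies between $3\ell(W)$ and $3\ell(W)/\alpha$, since a wider
slab could be replaced by a half space. We must show that the narrow cubes form a
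Carleson family.

Let $W$ be narrow, of side $\ell$. Let $W^+$ be flat, with
$10\ell\le\ell(W^+)\le10\Lambda\ell$ and $|x_W-x_{W^+}|\le C\ell$, where $C$ is
independent of $\alpha$. Then
\begin{equation}\label{narrow}
a_{W^+}(x_W)<\ell.
\end{equation}
Otherwise one endpoint $p$ of the segment through $x_W$ perpendicular to the two
walls of $Z$ would have $a_{W^+}(p)\ge\ell$. Since
$|p-x_W|\le3\ell(W^+)/(10\alpha)$, a dyadic cube containing $p$ with side in
$(\ell/4L,\ell/2L]$ would be both thick and thin.

Let $H\supset Z$ be the half space bounded by the wall nearest to $x_W$. Apply
\eqref{cover}, with parameter $\alpha'$, at the point of height $\alpha\ell/2$ on
the perpendicular from $x_W$ to that wall. This gives a Whitney cube $T(W)$, of
side comparable to $\alpha\ell$, which is $\alpha$-adapted to $H$. Let $\cT(W)$ be
the tree consisting of all flat cubes that can be joined to $T(W)$ by a chain.

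\emph{Each cube belongs to at most $C_\alpha$ of the trees $\cT(W)$.} Suppose it
belongs to $\cT(W)$ and to $\cT(W_1)$, with $\ell(T(W_1))\ge10\ell$. Apply
\eqref{step} to its chains leading to $T(W)$ and to $T(W_1)$. We find a member of
the second chain that is $\Lambda^6$-close to $T(W)$ and aligned with it. After
$O(\log(1/\alpha))$ further steps, that chain reaches a cube $W^+$ as in
\eqref{narrow}. Lemma \ref{align}, applied at each step and to the two half
spaces $H$ and $H_{T(W)}$, gives
\[
a_{W^+}(x_W)\ge\dist(x_W,\partial H)-C\alpha\log(1/\alpha)\,\ell\ge\ell.
\]
This contradicts \eqref{narrow}. So all narrow cubes whose trees contain a given
cube are $C_\alpha$-close to one another, which proves the assertion.

Fix a finite family of narrow cubes in $\cW(B)$, and let $t$ be smaller than all
the sides $\ell(T(W))$. Let $\cX$ consist of the flat cubes in $\cW(CB)$ that have
a wild child or have side in $[t/\Lambda,t]$. The cubes of one given side split
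into boundedly many families to which (d1) applies. With Lemma \ref{layer}, this
gives $\sum_\cX\ell(W')^d\le Cr^d$. So it suffices to prove that
\begin{equation}\label{charge}
\ell(W)^d\le C_\alpha\sum_{W'\in\cT(W)\cap\cX}\ell(W')^d.
\end{equation}

Let $D$ be the domain of $\cT(W)$, write $T=T(W)$, and let
$\xi\in\partial D\cap B(x_T,9L\ell(T))$. Starting with $T_0=T$, we construct cubes
$T_i\in\cT(W)$ with $|\xi-x_{T_i}|\le9L\ell(T_i)$. Suppose $T_i\notin\cX$. By
Proposition \ref{dom}(i), $|a_{T_i}(\xi)|\le C\theta\ell(T_i)$. Let $T_{i+1}$ be
given by \eqref{cover} at the point $\xi+\ell(T_i)e_{T_i}/20$. Then
\[
\frac{\ell(T_i)}{160L}\le\ell(T_{i+1})\le\frac{\ell(T_i)}{10},\qquad
|\xi-x_{T_{i+1}}|\le9L\ell(T_{i+1}),
\]
and $T_{i+1}$ is a child of $T_i$. It is not wild because $T_i\notin\cX$, and it
is not narrow by \eqref{narrow}. So it is flat, and it belongs to $\cT(W)$. The
construction must reach a cube of $\cX$. Therefore the closed balls with centers
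$x_{W'}$ and radii $9L\ell(W')$, $W'\in\cT(W)\cap\cX$, cover
$\partial D\cap B(x_T,9L\ell(T))$. Since $\partial D$ is Ahlfors regular and meets
$B(x_T,4L\ell(T))$, inequality \eqref{charge} follows. This proves (d2).

\smallskip\noindent{\bf Proof of (d3).}
By (d2) and \eqref{tops}, it is enough to show that
$\sum_{W\in\cT}\gamma(W)\ell(W)^d\le C\ell(T)^d$ for every tree $\cT$. Let $D$ be
its domain. Let $v=1-w_D$ on $D\cap\Omega$ and $v=0$ on $D\cap K$. This function
agrees q.e.\ with a subharmonic function on $D$. Put
\[
\cT'=\Bigl\{W\in\cT:\fint_{W\cap\Omega}v\le\tau/2\Bigr\}.
\]
For $W\in\cT\setminus\cT'$, Lemma \ref{opa} gives
$\gamma(W)\ell(W)^d\le C\int_{2W}\delta_D\,d\Delta v$. By Lemma \ref{sub}, these
cubes contribute at most $C\ell(T)^d$.

To show that $\gamma(W)\chi_{\cT'}(W)$ is a Carleson sequence we use Lemma
\ref{jn}. Let $\cF\subset\cT'\cap\cW(B)$ be finite. Apply Lemma \ref{greedy} with
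the domain $D$, and then Lemma \ref{model} with $\Omega'=\Omega\cap D$ and
$\kappa$ small. Let $W\in\cF$, of side $\ell$, be light and not exceptional for
either lemma. Consider the convex sets
\[
R^+=\{a_W>\ell/4\}\cap B(x_W,\Lambda^2\ell),\qquad
R^-=\{a_W<-\ell\}\cap B(x_W,\Lambda^2\ell).
\]
By \eqref{adapt} and Proposition \ref{dom}(i), dyadic cubes of side about
$\ell/(100L)$ that meet $R^+$ are thin relative to $\Omega'$. Those within
$\ell/2$ of $R^-$ lie outside $D$, so they are thick relative to $\Omega'$. Since
$O$ is a union of half spaces, Lemma \ref{model}(ii) shows that $\partial O$
misses $R^+$ and that $O$ misses $R^-$.

By \eqref{nondeg} there is $y\in2MW$ with $V_0(y)\ge c_2\ell/2$. Now
$y\pm6L\ell e_W\in R^\pm$, and $V_0$ is convex and vanishes on $R^-$. Hence
$V_0(y+6L\ell e_W)\ge c_2\ell/2$. So $R^+\subset O$, and $V_0$ is affine and
positive on $R^+$. Since $B(x_W,\ell)\subset R^+$, it follows that
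$V_0(x_W)\ge c\ell$, with $c$ independent of $\kappa$. Therefore
$\fint_WV\ge c\ell/2$, and Lemma \ref{opa} gives
$\gamma(W)\ell^d\le C\sigma(2W)$. The cubes $2W$ have bounded overlap, so the sum
over these $W$ is at most $Cr^d$. This proves (d3).

\section{Proof that (d) implies (e) and (a$^*$), and of the theorems}

Assume (d) for some $\beta$, and let $0<\eta\le1/4$. Fix $\theta$ and $\alpha$ as
in Proposition \ref{dom}. Constants may now depend on them. For a large constant
$R$ put
\[
b_W=\sum\{\gamma(W'):W'\in\cW\text{ is $R$-close to }W\}.
\]
By (d3) this is a Carleson sequence.

\begin{lemma}\label{stop}
For each $\zeta>0$ and each $B$ there is a family $\cS\subset\cW$ such that
$\cW(B)\setminus\cS$ is covered by disjoint trees in $\cW(CB)$,
\[
\sum_{W\in\cS\cap\cW(B)}\ell(W)^d+\sum_T\ell(T)^d\le C_\zeta r^d,
\]
and $\sum b_W\le\zeta$ along each designated chain of each tree.
\end{lemma}

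\begin{proof}
Define $S(W)=b_W+S(\pi W)$ if $W$ is flat and $\ell(W)\le r$, and $S(W)=0$
otherwise. Let $\cS$ consist of the cubes that are not flat, and of the flat
cubes for which $(S(\pi W),S(W)]$ meets $t+\zeta\Z$. If $t$ is uniformly
distributed in $[0,\zeta)$, a flat cube lies in $\cS$ with probability at most
$b_W/\zeta$. So by (d2) there is a $t$ with
$\sum_{\cS\cap\cW(CB)}\ell(W)^d\le C_\zeta r^d$. Now use \eqref{tops}. Along a
designated chain the intervals $(S(\pi W),S(W)]$ are consecutive and miss
$t+\zeta\Z$, so their total length is at most $\zeta$.
\end{proof}

Let $\cT$ be one of these trees, with domain $D$. Let $I$ range over the maximal
dyadic cubes with $\ell(I)\le\theta^2\inf_Iq$ that meet $D$. These cubes cover
$D$. We have $\ell(I)\sim\theta^2q$ on $10I$, and the cubes $2I$ have overlap at
most $N_0=N_0(n)$. Take $x\in D$ in the interior of $I$, and let $W=W(x,q(x))$.
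Proposition \ref{dom}(ii) and \eqref{cover} show that $I$ lies in a Whitney cube
$W_I$, with $3W_I\subset H_W$, and that $I$, $W_I$ and $W$ are $C$-close. In
particular $\gamma(I)\le C\gamma(W_I)$, and $I\mapsto W_I$ is boundedly many to
one. If $R$ is large, it follows that
\begin{equation}\label{Isum}
\gamma(I)\le C\zeta,\qquad
\sum_I\gamma(I)\ell(I)^d\le C\sum_{W\in\cT}b_W\ell(W)^d.
\end{equation}

\begin{lemma}\label{hit}
If $\zeta$ is small enough, then $w_D\le\sum_IU_I+\eta/2$ on $D\cap\Omega$.
\end{lemma}

\begin{proof}
Let $p_I$ be the probability of meeting $K\cap I$ before leaving $D$, so that
$w_D\le\sum p_I$. By Proposition \ref{dom}(i) there is a closed ball $B'$,
disjoint from $D\cup3I$, whose radius and distance to $I$ are comparable to
$\ell(I)$. The capacitary potential of $K\cap I$ in $\R^n\setminus B'$ majorizes
$p_I$, and its measure has mass at most $\gamma(I)\ell(I)^{d-1}$. So
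$p_I\le C\gamma(I)$ on $\partial(2I)$. Let $B_I=B(x_I,C\ell(I))$ contain $2B'$ and
$3I$. From any point of $2I\cap D$, Brownian motion reaches $B'$ inside $B_I$
with probability at least $c$, and it then exits $D$ in $B_I$. The strong Markov
property gives
\[
p_I(x)\le U_I(x)+C\gamma(I)\,\omega(x,B_I\cap\partial D,D).
\]
Hence
\[
w_D\le\sum_IU_I+C\sup_{\xi\in\partial D}\ \sum_{I:\ \xi\in B_I}\gamma(I).
\]
If $\xi\in B_I$, then $q(\xi)\le C\ell(I)$. Given finitely many such $I$, let $t$
be the larger of $q(\xi)$ and their least side. If $R$ is large, each of the cubes
$W_I$ is $R$-close to a member of the designated chain from $W(\xi,t)$. So the
last sum is at most $C\zeta$, where $C$ does not depend on $\zeta$.
\end{proof}

\noindent{\bf Proof of (a$^*$).}
Take $\eta=1/4$ and put $\varphi=(1-8\sum_IU_I)^+$. Then $\varphi=0$ q.e.\ on
$K\cap D$, and $w_D<1/4$ at points of $D\cap\Omega$ where $\varphi>0$. Let
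$W\in\cT$ have side $\ell$. Each $I$ with $2I\cap W\ne\emptyset$ is $C$-close to
$W$, because $q\sim\ell$ on $W$. So $\varphi u$, extended by zero, belongs to
$W^{1,2}(W)$, and
\[
\int_W|\nabla(\varphi u)|^2\le2\int_{W\cap\{w_D<1/4\}}|\nabla u|^2
+Cb_W\ell^{d-1},\qquad
\int_{W\cap\Omega}|u-\varphi u|^2\le Cb_W\ell^n.
\]
Poincar\'e's inequality gives
\[
\osc(u,W)^2\ell^d\le C\int_{W\cap\{w_D<1/4\}}|\nabla u|^2\,\delta_D+Cb_W\ell^d.
\]
Sum over $W\in\cT$ using \eqref{cmeD}, and then over the trees. For $W\in\cS$ use
$\osc(u,W)\le2$. Lemma \ref{stop} then gives (a$^*$).

\smallskip\noindent{\bf Proof of (e).}
Now let $\beta$ be small in terms of $\eta$ and $n$. By the coarea formula, the
boxing inequality [Gu] and \eqref{pot}, for any cube $Q$ and any $t>0$ the open
set $\{U_Q>t\}$ is covered by dyadic cubes $P$ that meet it and satisfy
\begin{equation}\label{box}
\sum\ell(P)^d\le Ct^{-1}\gamma(Q)\ell(Q)^d.
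\end{equation}
Apply Lemma \ref{stop} to $2B$. We use two kinds of pairs $(D,Y)$.

For each tree, let $D$ be its domain. Cover each set $\{U_I>\eta/2N_0\}$ as in
\eqref{box}, call the covering cubes \emph{exceptional}, and remove them from $D$
to obtain $Y$. By Lemma \ref{hit}, $w_D\le\eta$ on $Y\cap\Omega$. By \eqref{Isum},
the exceptional cubes of all the trees satisfy $\sum\ell(P)^d\le Cr^d$. If $\zeta$
is small, a cube $P$ arising from $I$ has $\ell(P)\le\ell(I)$. So if $P$ meets a
cube $W$ of the same tree, then $\ell(P)\le\ell(W)/2$.

For certain thin cubes $Q$, which we call \emph{single}, let $D=2Q$. Cover
$\{U_{2Q}>\eta\}$ as in \eqref{box}, again call the covering cubes exceptional,
and remove them to obtain $Y$. Then $w_D\le U_{2Q}\le\eta$ on $Y\cap\Omega$. By
the choice of $\beta$,
\begin{equation}\label{decay}
\sum\ell(P)^d\le C\beta\eta^{-1}\ell(Q)^d\le2^{-d}\ell(Q)^d.
\end{equation}
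Call a dyadic cube \emph{initial} if it meets $B$ and has side in $(r/2n,r/n]$.
The single cubes are the thin initial cubes, the cubes of $\cS\cap\cW(2B)$, and,
recursively, all thin exceptional cubes. The perimeter of each $Y$ is at most
$\HH^d(\partial D)+2n\sum\ell(P)^d$. So Lemma \ref{stop} and the geometric decay
in \eqref{decay} give
\[
\sum\bigl((\diam D)^d+\Per(Y)\bigr)\le Cr^d.
\]

Suppose that $x\in\Omega\cap B$ lies in none of the sets $Y$. Let $P\ni x$ be an
initial or exceptional cube of side at most $r/n$. If $P$ is thin, it is single.
If $P$ is thick, it contains a cube of $\cW(2B)$ that contains $x$, because all
small cubes containing $x$ are thin. In either case $x$ lies in a cube
$Q\subset P$ that is single or belongs to a tree. So $x$ lies in the corresponding
domain $D$. Since $x\notin Y$, it lies in an exceptional cube of side at most
$\ell(Q)/2$. That cube arises from a nonzero capacitary potential, and so
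$\delta(x)\le C\ell(Q)$. Repeating the argument gives $\delta(x)=0$, which is
impossible. This proves (e).

\smallskip\noindent{\bf Proofs of Theorem \ref{thm3} and Theorem \ref{thm1}.}
By Cases I and III of Section 4, each of (a$^*$) and (b) implies (c) for all small
$\beta$. By Section 7, (c) implies (d). We have just seen that (d) implies
(a$^*$) and (e), and by Section 2, (e) implies (a) and (b). This proves Theorem
\ref{thm3} and Part A of Theorem \ref{thm1}. Part B follows in the same way from
Case II of Section 4.

\smallskip\noindent{\bf Proof of Theorem \ref{thm2} Part B.}
By Sections 4 and 7, (d) holds for all small $\beta$. Take $\beta$ small in terms
of the constant in \eqref{cdc}. If $Q$ is thin and
$\ell(Q)\le\diam\partial\Omega$, then $2Q$ misses $\partial\Omega$, and so
$2Q\subset\Omega$. Each domain used in the proof of (e) is covered by the doubles
of thin cubes of side at most $Cr$. So these domains lie in $\Omega$ when
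$r\le c\diam\partial\Omega$, and they give the required covering.

Let $B$ be a larger ball. We may assume that it meets $\partial\Omega$, since
otherwise $\Omega\cap B$ is $B$ or is empty. The part of $B$ within distance
$\diam\partial\Omega$ of $\partial\Omega$ is covered by boundedly many balls of
the size just treated. The rest of $\Omega\cap B$ is covered by balls
$B(x,\delta(x)/2)$ with $\delta(x)\le2r$, using boundedly many of each dyadic
size. This completes the proof. \qed

\end{document}
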